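\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newcommand{\rmd}{{\mathrm d}}
\newcommand{\rme}{{\mathrm e}}
\newcommand{\rmi}{{\mathrm i}}
\newcommand{\Ord}{{\mathrm O}}
\newcommand{\littleo}{{\mathrm o}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
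\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Strong Scars on Unstable Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that eigenfunctions of the Laplace operator on a smooth closed surface
with chaotic geodesic flow can concentrate entirely on one unstable closed
geodesic. Any closed geodesic of any closed oriented hyperbolic surface becomes
such a scar after a suitable change of the metric away from the geodesic. The
new geodesic flow has non-zero Lyapunov exponents and is Bernoulli. The new
metric has no conjugate points and is a $C^\infty$ limit of Anosov metrics. It
follows that the known entropy bounds for semi-classical measures do not extend
to surfaces without conjugate points.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold, and consider normalised solutions
of $-\Delta\psi_j=\lambda_j\psi_j$ with $\lambda_j\to\infty$. A probability
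measure $\mu$ on the unit tangent bundle $SM\simeq S^*M$ is the
\emph{semi-classical measure} of the sequence if
$\langle A\psi_j,\psi_j\rangle$ tends to the $\mu$-average of the principal
symbol of $A$, for every pseudo-differential operator $A$ of order zero. Every
sequence has a subsequence with a semi-classical measure, and these measures
are invariant under the geodesic flow. When the flow is ergodic, a density-one
subsequence of any eigenbasis has Liouville measure as its limit
\cite{Sc,CdV,Z1}.

The most singular possibility for the remaining eigenfunctions is a ``strong
scar'': a semi-classical measure which charges an isolated, unstable periodic
orbit. The question of whether chaotic systems can have strong scars goes back
to Heller's numerical observations \cite{He}. They do occur in some models.
Faure, Nonnenmacher and De~Bi\`evre \cite{FNdB} found them for quantised cat
maps. Berkolaiko, Keating and Winn \cite{BKW} constructed eigenfunctions of star
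graphs which localise completely on a pair of bonds, and pointed out that the
cat maps were then the only systems for which strong scarring had been proved.

For the Laplace operator, most of what is known points the other way (see
\cite{N} for a recent survey). Rudnick and Sarnak \cite{RS} conjectured that in
negative curvature Liouville measure is the only semi-classical measure, and
Lindenstrauss \cite{L} proved this for Hecke eigenfunctions on compact
arithmetic surfaces. Anantharaman \cite{A} showed that if the flow is Anosov
then every semi-classical measure has positive Kolmogorov--Sinai entropy
$h_{\rm KS}$, so that it cannot be carried by a closed geodesic. Following
work of Anantharaman and Nonnenmacher \cite{AN}, Rivi\`ere proved
\begin{equation}\label{eq:entropy}
  h_{\rm KS}(\mu)\geq\frac12\int_{SM}\chi^+\,\rmd\mu,
\end{equation}
where $\chi^+$ is the upper Lyapunov exponent, for Anosov surfaces \cite{R1} and
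for surfaces of non-positive curvature \cite{R2}. Both classes are free of
conjugate points, and it is asked in \cite{AN,R2} whether that property alone
suffices. On Anosov surfaces semi-classical measures also have full support
\cite{DJN}.

The known examples of concentration give up the ergodicity of the flow, the
instability of the orbit, or the exactness of the eigenfunctions. Colin de
Verdi\`ere and Parisse \cite{CP} found eigenfunctions concentrating on an
unstable geodesic of a surface of revolution, where the flow is integrable.
Hassell \cite{Ha} proved that almost every stadium billiard has exceptional
eigenfunctions (for recent work see \cite{LL,LZ}), but these are associated with
the neutral family of bouncing-ball orbits. The states concentrating on
unstable orbits in \cite{Br,EN,ES} are quasi-modes of logarithmic width, whose
spectral windows contain a number of levels that grows like a power of the
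energy. Zelditch \cite{Z2} recorded that no ergodic geodesic flow was known to
have eigenfunctions scarring on a hyperbolic closed geodesic, and we are not
aware of a later example.

We construct such examples here. The scar carries the whole mass of the
eigenfunctions, and the metric lies on the boundary of the set of Anosov metrics.

\subsection{Main results}

For an oriented closed geodesic $\gamma$ we write $\bar\gamma$ for its reverse,
and $\delta_\gamma$ for the invariant probability measure on the corresponding
orbit in $SM$.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a closed, connected, oriented surface of constant curvature
$-1$, let $\gamma$ be a primitive closed geodesic, and let $V\subset M$ be a
non-empty open set. There is a $C^\infty$ metric $g$ on $M$, equal to $g_0$ in a
neighbourhood of $\gamma$, with the following properties.
\begin{enumerate}
\item[(i)] There is a sequence of real eigenfunctions of $\Delta_g$ whose
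semi-classical measure is $\frac12(\delta_\gamma+\delta_{\bar\gamma})$.
\item[(ii)] With respect to Liouville measure, the geodesic flow of $g$ is
ergodic, has $\chi^+>0$ almost everywhere, and is Bernoulli.
\item[(iii)] The metric $g$ has no conjugate points, and is a $C^\infty$ limit
of metrics with Anosov geodesic flow.
\end{enumerate}
Moreover $g$ can be taken arbitrarily close to $g_0$ in the $C^1$ topology on
$M$, and in the $C^\infty$ topology on $M\setminus V$.
\end{theorem}

Since $g=g_0$ near $\gamma$, this orbit remains isolated and unstable, with
Lyapunov exponent $1$. The measure in (i) has zero entropy, so the question of
\cite{AN,R2} has a negative answer.

\begin{corollary}
On every closed orientable surface of genus at least two there is a smooth
metric without conjugate points, and with Bernoulli geodesic flow, for which
\eqref{eq:entropy} fails. Neither the positive entropy nor the full support of
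semi-classical measures extends from Anosov metrics to their $C^\infty$ closure.
\end{corollary}

\begin{remark}
By \cite{A,R2}, a metric satisfying (i) with $\gamma$ unstable cannot be Anosov
and must have positive curvature somewhere. Ours has positive curvature only
inside $V$. The theorem does not contradict the conjecture of \cite{RS}. The
metric is specially constructed, and we give no bound on the growth of the
eigenvalues in (i).
\end{remark}

The idea of the proof is as follows. We place in $V$ a thin lens, which turns a
beam diverging from $\bar\gamma$ into a beam converging to $\gamma$. The lens is
arranged to produce infinitely many bands of closed geodesics. The
$j^{\rm th}$ band follows $\gamma$ for about $j^2$ periods, turns round, and
comes back along $\bar\gamma$ (sections \ref{sec:2} and \ref{sec:3}).
Converging and diverging beams thus occupy different parts of phase space, and
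this lets us rule out conjugate points and prove ergodicity (section
\ref{sec:4}). Next, an arbitrarily small conformal change outside a band makes
its edges reflect waves almost perfectly, and this yields an exact
eigenfunction which avoids the region of the change (section \ref{sec:5}).
Treating the bands one at a time proves the theorem (section \ref{sec:6}).

Several ingredients have earlier sources. Ballmann, Brin and Burns \cite{BBB}
used positive curvature to turn an unstable Jacobi field into a stable one
without creating conjugate points, and Burns \cite{Bu} constructed a non-flat
band of closed geodesics on a surface without conjugate points. Section
\ref{sec:5} combines spectral averaging, familiar from random Schr\"odinger
operators (see \cite{CH}), with Hassell's counting of eigenvalue crossings
\cite{Ha}.

\section{Geodesics asymptotic to $\gamma$}\label{sec:2}

In this section geodesics are those of $g_0$. They are oriented and have unit
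speed, and $\bar\sigma(t)=\sigma(-t)$. Given closed geodesics
$\gamma_1,\gamma_2$, a \emph{connection} from $\gamma_1$ to $\gamma_2$ is a
geodesic with a lift to the universal cover which shares its initial point at
infinity with a lift of $\gamma_1$, shares its final point with a lift of
$\gamma_2$, and lies strictly to the left of both.

\begin{lemma}
There is a connection $\sigma$ from $\bar\gamma$ to $\gamma$ which meets $V$,
and a connection $\eta$ from $\gamma$ to $\bar\gamma$.
\end{lemma}
\begin{proof}
Take any lift of a closed geodesic and any open arc of the circle at infinity.
The pairs of fixed points of deck transformations are dense among pairs of
points at infinity. Hence some deck transformation has its attracting point in
the arc and its repelling point to the left of the lift. A high power of it
produces a lift whose right-hand half-plane meets the circle at infinity only
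inside the arc. Do this for $\gamma_1$ and $\gamma_2$, with two short arcs around
the ends of a geodesic which meets a lift of $V$. Then join the initial point of
the first lift to the final point of the second.
\end{proof}

Both $\sigma$ and $\bar\sigma$ lead from $\bar\gamma$ to $\gamma$, and both
$\eta$ and $\bar\eta$ lead from $\gamma$ to $\bar\gamma$. Let $Z\subset M$ be the
compact set $\gamma\cup\sigma\cup\eta$. Away from $\gamma$ it is locally a finite
union of geodesic arcs. Write $D_t$ for the disc of radius $t$ about
$\sigma(0)$. We choose the origin on $\sigma$, and $a>0$, so that the closure of
$D_{10a}$ is embedded, lies in $V$, and meets $Z$ only in the diameter
$\sigma([-10a,10a])$.

\begin{lemma}\label{lem:trapped}
If $\Omega$ is a small enough closed neighbourhood of $Z$, every invariant
probability measure carried by geodesics contained in $\Omega\setminus D_a$ is a
combination of $\delta_\gamma$ and $\delta_{\bar\gamma}$.
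\end{lemma}
\begin{proof}
Otherwise, as $\Omega$ shrinks to $Z$, there are ergodic measures of this kind
other than $\delta_\gamma$ and $\delta_{\bar\gamma}$. A Hausdorff limit of their
supports is invariant and chain transitive. It consists of geodesics contained
in $Z\setminus D_a$, that is, of some of $\gamma,\bar\gamma,\eta,\bar\eta$. None
of these leads from $\bar\gamma$ to $\gamma$, so the limit is $\gamma$ or
$\bar\gamma$. But a hyperbolic closed orbit has a neighbourhood containing no
other complete orbit.
\end{proof}

We fix such an $\Omega$, equal to the closure of its interior. We take it so thin
that $\Omega\cap D_{10a}$ is within distance $a$ of the diameter, and that the
following holds for all metrics sufficiently $C^1$-close to $g_0$:
\begin{itemize}
\item[$(*)$] whenever a complete geodesic contained in $\Omega$ meets $D_{6a}$,
it runs alongside $\sigma$ or $\bar\sigma$ from one side of $D_{8a}$ to the other.
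\end{itemize}

We shall use two identifications of the universal cover with the upper
half-plane. The \emph{first model} preserves orientation. In it $\gamma$ lifts
to the imaginary axis, directed downwards, and $\sigma$ lifts to the geodesic
$\tilde\sigma$ from $1$ to $0$. Then $\eta$ has a lift running from $\infty$ to
a point $\kappa>0$, on which $\eta(0)$ is a point $\kappa+\rmi R$. The
\emph{second model} reverses orientation, and has the same description with
$\bar\sigma,\bar\eta$ in place of $\sigma,\eta$. Moving the origin of $\eta$
multiplies the two values of $R$ by reciprocal factors, so we may assume that
they are equal. The two values of $\kappa$ need not be.

Let $\beta$ be the geodesic orthogonal to $\eta$ at $\eta(0)$, and let $\ell$ be
the length of $\gamma$. In either model, for $\eps\in\rme^{-\ell\N}$, the curves
\[
  \eta_\eps=\{\Re z=\kappa\eps\},\qquad
  \beta_\eps=\{|z-\kappa\eps|=R\eps\}
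\]
are lifts of $\eta$ (or $\bar\eta$) and of $\beta$. In both models the side
$\Re z>\kappa\eps$ corresponds to the left of $\eta$. We also allow $\eps=0$, for
which $\eta_0$ is the lift of $\gamma$.

Call a geodesic segment or ray \emph{$\delta$-guided} if, in one of the models
and for some $\eps\in\{0\}\cup\rme^{-\ell\N}$, it has a lift which never enters
$\{|z-\kappa\eps|<R\eps\}$, and whose tangent vector at time $t\geq0$ is at first
within $\delta$ of that of $\tilde\sigma$ at time $5a+t$, and thereafter within
$\delta$ of a downward tangent vector of $\eta_\eps$.

\begin{lemma}\label{lem:guided}
For small $\delta$, a $\delta$-guided segment lies in the interior of $\Omega$,
and meets $D_{6a}$ only in an initial piece along which it moves away from
$\sigma(0)$. It has no oriented subsegment in common with the reverse of a
$\delta$-guided segment.
\end{lemma}
\begin{proof}
The first assertion follows from the choice of $D_{10a}$. Let $Y\subset SM$ be the
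compact set of vectors tangent to $\gamma$, to $\sigma$ and $\bar\sigma$ at times
$t\geq5a$, and to $\eta$ and $\bar\eta$ at times $t\leq0$. Guided segments stay
within $\Ord(\delta)$ of $Y$, and $Y\cap(-Y)=\{\pm\dot\eta(0)\}$. So a vector
common to a guided segment and a reversed one is close to $\pm\dot\eta(0)$. Its
geodesic therefore crosses $\beta$ near $\eta(0)$, transversally, at a unique
small time $t$. On a guided segment such a vector can occur only where the lift
is close to $\eta_\eps\cap\beta_\eps$. The lift has not crossed $\beta_\eps$, so
$t\geq0$. For the reversed segment we get $t\leq0$. Thus $t=0$, which cannot hold
along a whole subsegment.
\end{proof}

We fix such a $\delta$ and say simply ``guided''.

\section{The lens}\label{sec:3}

Put $\omega(x)=\rme^{-1/x}$ for $x>0$ and $\omega(x)=0$ for $x\leq0$. The smooth
step function $\vartheta(x)=\omega(x)/(\omega(x)+\omega(1-x))$ satisfies
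$\vartheta'\geq\min(\vartheta,1-\vartheta)$. For $j\geq1$ let
\[
  \eps_j=\rme^{-\ell j^2},\qquad I_j=[2^{-j},\tfrac32\,2^{-j}].
\]
Define $\eps(s)$ to be $0$ for $s\leq0$, $\eps_j$ on $I_j$, $\eps_1$ for
$s\geq\frac12$, and $\eps_{j+1}+(\eps_j-\eps_{j+1})\vartheta(2^{j+2}s-3)$ in the
gap between $I_{j+1}$ and $I_j$. This function is smooth and non-decreasing, it
vanishes to infinite order at $0$, and $\eps'>0$ in the gaps. If $\hat\eps(s)$
denotes an element of $\{0,\eps_1,\eps_2,\ldots\}$ nearest to $\eps(s)$, then
\begin{equation}\label{eq:eps}
  |\eps-\hat\eps|\leq\eps',\qquad (\eps'')^2\leq C\eps'.
\end{equation}
The second inequality holds because $\eps'$ is non-negative and has bounded
second derivative.

In either model consider, for small $s$, the geodesic from $P(s)$ to $Q(s)$, where
\begin{equation}\label{eq:PQ}
  P=\kappa\eps+R\eps\coth\bigl(R\eps(1+s)\bigr),\qquad
  Q=\kappa\eps+R\eps\tanh\bigl(R\eps(1+s)\bigr)
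\end{equation}
and $\eps=\eps(s)$. These expressions are smooth in $(s,\eps)$, and reduce to
$1/(1+s)$ and $0$ at $\eps=0$. For $s\in I_j$ the geodesic meets $\beta_{\eps_j}$
orthogonally, at distance $2R\eps_j(1+s)$ to the left of $\eta$. This is the same
point of $\beta$ in the two models.

Let $\sigma_s^+$ be the geodesics obtained from the first model, and
$\sigma_s^-$ the reverses of those obtained from the second. Then
$\sigma_0^\pm=\sigma$. Since $P'(0)=-1$ and $Q'(0)=0$, the normal variation of
each family at $s=0$ is nowhere zero and points to the left of $\sigma$. Each
family therefore gives coordinates $(r,s)$ near $\sigma([-6a,6a])$, with
$\sigma(r)=(r,0)$, in which $g_0=\rmd r^2+f_\pm(r,s)^2\rmd s^2$. The \emph{lens}
is a metric
\[
  g_1=\rmd r^2+f(r,s)^2\rmd s^2,\qquad
  f=1\ \mbox{ for }|r|\leq a,\qquad f=f_\pm\ \mbox{ for }\pm r\geq2a,
\]
where the smooth function $f>0$ is still to be chosen. We transfer it to a
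neighbourhood of $\sigma([-6a,6a])$ by matching the Fermi coordinates of $g_1$
about $\{s=0\}$ with those of $g_0$ about $\sigma$. Then $g_1$ agrees with $g_0$
to first order along $\sigma$. For $\pm r\geq3a$ and small $s$ we have $g_1=g_0$,
and the curves of constant $s$ are the $\sigma_s^\pm$. For $|r|\leq a$ the
coordinates $(r,s)$ are the Fermi coordinates.

Unit vectors for different metrics will be identified by rescaling. If $X_g$
generates the geodesic flow of $g$, and $K_g$ is the curvature, put
\[
  \cR_g(u)=X_gu+u^2+K_g
\]
for functions $u$ on $SM$. Recall that $u=\dot J/J$ solves the Riccati equation
$\cR_g(u)=0$ along a geodesic when $J$ solves the Jacobi equation
$\ddot J+K_gJ=0$.

Label the $g_1$-geodesics close to $\sigma$ by the values $(s_0,v)$ of $s$ and of
the momentum $f^2\dot s$ at $r=0$. Define $u_1$ along them by
\begin{equation}\label{eq:u1}
  \cR_{g_1}(u_1)=-W,\qquad W=\bigl(\eps'(s_0)+v^2\bigr)^2,\qquad u_1|_{r=0}=0.
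\end{equation}
On $\sigma$ itself $u_1=\partial_rf/f$. Setting $u_1(-\xi)=-u_1(\xi)$ and
$W(-\xi)=W(\xi)$, we obtain a smooth solution of \eqref{eq:u1} on a compact
neighbourhood $\cN$ of $\pm\dot\sigma([-5a,5a])$ in $\{|r|\leq5a\}$.

Suppose $\xi\in\cN$ lies over $r=\pm5a$ and points outwards. Follow its
$g_0$-geodesic, and solve $\dot u+u^2-1=0$ with initial value $u_1(\xi)$. The
\emph{tail} of $\xi$ is the part of this geodesic up to the first zero of $u$,
or the whole ray if $u\equiv-1$. The main geometric step is the following.

\begin{proposition}\label{prop:lens}
One can choose $f$ and $\cN$ so that, for every such $\xi$, we have
$-1\leq u_1(\xi)<0$ and the tail of $\xi$ is guided. For large $j$ and
$s\in I_j$, the curve $[-5a,5a]\times\{s\}$ and the two tails at its ends form a
closed geodesic.
\end{proposition}
\begin{proof}
We treat $r=5a$ in the first model. The other end is treated in the same way in
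the second model, using only the values of $f$ for $r\leq0$. Describe the
geodesic from $p$ to $q$, with $(p,q)$ near $(1,0)$, by coordinates $(x,\theta)$
defined by
\begin{equation}\label{eq:theta}
  p=P(x),\qquad \frac1{p-q}=\frac1{P(x)-Q(x)}-\frac{\theta}{P'(x)}.
\end{equation}

\emph{Choice of $f$.} The invariant area form on the space of geodesics is a
constant multiple of $(p-q)^{-2}\rmd p\wedge\rmd q=-\rmd x\wedge\rmd\theta$. So the
map $(s_0,v)\mapsto(x,\theta)$, which sends a geodesic of the lens to its
continuation, has constant Jacobian $A_0\neq0$. It sends $(s,0)$ to $(s,0)$.
Hence the lines of constant $v$ become graphs
\[
  \theta=\Theta(x,v)=A_0v+B(x)v^2+\Ord(v^3).
\]
Let $(s_1,v_1)$ be the position and momentum at $r=3a$. Hamilton's equations give
\[
  v_1=v-\tfrac12A'(s_1)v^2+\Ord(v^3),\qquad A(s)=\int_0^{3a}f(r,s)^{-2}\rmd r.
\]
The map $(s_1,v_1)\mapsto(x,\theta)$ does not depend on the choice of $f$, so
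$B=B_0-\frac12A_0A'$ with $B_0$ independent of $f$. By adding to $f$ a multiple
of $s^2$ times a bump function supported in $a<r<2a$, we can give $A''(0)$ any
value. Thus, for any prescribed $\Lambda$, we can arrange that
\begin{equation}\label{eq:margin}
  \partial_x\Theta\geq\Lambda\Theta^2\qquad\mbox{near }(0,0).
\end{equation}
We shall take $\Lambda$ large. Below, $\littleo(\cdot)$ refers to the limit
$(x,\theta)\to0$ with $f$ fixed, and $\eps$, $\hat\eps$ and the derivatives of
$\eps$ are evaluated at $x$.

\emph{The end of the tail.} The geodesic from $p$ to $q$ is
$z=(q+\rmi py)/(1+\rmi y)$, with $y=\rme^{-t}$. Along it
$u=(m-y^2)/(m+y^2)$, where $m=m(\xi)$ is smooth and vanishes at
$\xi=\dot\sigma(5a)$. If $m\geq0$, the tail ends at $y=\sqrt m$. Since
\[
  |z-\kappa\eps|^2=\frac{(q-\kappa\eps)^2+(p-\kappa\eps)^2y^2}{1+y^2},
\]
the point $z$ lies on or outside $\beta_\eps$ exactly when
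\begin{equation}\label{eq:outside}
  y^2\geq\fm_\eps:=\frac{R^2\eps^2-(q-\kappa\eps)^2}{(p-\kappa\eps)^2-R^2\eps^2}.
\end{equation}

A variation $(\rmd p,\rmd q)$ of the end points gives a Jacobi field proportional
to $y^{-1}\rmd q-y\,\rmd p$, and so corresponds to $m=-\rmd q/\rmd p$. Geodesics
with equal $v$ are parallel in the flat part of the lens, so varying $s_0$ gives
a Jacobi field with $\dot J=0$ at $r=0$. By \eqref{eq:u1}, it follows that
$m=\tilde m+\Ord(W)$, where $\tilde m$ is the value of $-\rmd q/\rmd p$ along the
graph of $\Theta(\cdot,v)$. Differentiating \eqref{eq:theta},
\[
  \frac{1+\tilde m}{(p-q)^2}=\frac{1-Q'/P'}{(P-Q)^2}-\frac{\theta P''}{P'^3}
  +\frac{\partial_x\Theta}{P'^2}.
\]
Therefore
\[
  \tilde m-\fm_\eps=\Phi(x,\theta,\eps,\eps',\eps'')
  +(1+\littleo(1))\,\partial_x\Theta,
\]
where $\Phi$ is a smooth function of five variables, independent of $f$. It has
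three properties.

First, $\Phi=0$ when $\eps'=\eps''=0$. Indeed, for constant $\eps$ both $P$ and
$Q$ solve $z'=R^2\eps^2-(z-\kappa\eps)^2$. For any solution $q(x)$ of this
equation $P'/(P-q)+P$ is constant, and hence so is $\theta$. Along the curves of
constant $\theta$ we thus have $-\rmd q/\rmd p=\fm_\eps$. Second, $\eps''$ enters
$\Phi$ only through $\theta P''$. Third, $\partial\Phi/\partial\eps'=\kappa$ at
the origin, because for $x=\theta=\eps=0$ we have
$\Phi=-Q'/P'=\kappa\eps'/(1-\kappa\eps')$. With \eqref{eq:eps}, these give
\[
  \Phi=(\kappa+\littleo(1))\eps'+\Ord(\theta\eps'')
  \geq\tfrac34\kappa\eps'-C\theta^2,
\]
where $C$ does not depend on $\Lambda$.

Next, $\fm_\eps-\fm_{\hat\eps}=\littleo(\eps')$ by \eqref{eq:eps}. Also
$v=\Ord(\theta)$ and $s_0=x+\Ord(\theta)$, so that
$\eps'(s_0)=\eps'+\littleo(\theta)$ and $W=\littleo(\eps'+\theta^2)$. Using
\eqref{eq:margin}, we conclude that for large $\Lambda$ and small $(x,\theta)$,
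\begin{equation}\label{eq:m1}
  m\geq\fm_{\hat\eps}+\tfrac12\kappa\eps'+\tfrac12\Lambda\theta^2.
\end{equation}
Put $d=q-\kappa\hat\eps$. From \eqref{eq:eps}, \eqref{eq:PQ} and
\eqref{eq:theta} we get $|d|\leq2|\theta|+C(\eps'+\hat\eps^2)$, whence
$d^2\leq8\theta^2+\littleo(\eps'+\hat\eps^2)$. As
$\fm_{\hat\eps}\geq\frac12R^2\hat\eps^2-2d^2$, \eqref{eq:m1} implies
\begin{equation}\label{eq:m2}
  m\geq(\Lambda/16-2)\,d^2\geq0 .
\end{equation}

\emph{Conclusion.} Since $m$ is small and non-negative, $-1\leq u_1(\xi)<0$. By
\eqref{eq:outside} and \eqref{eq:m1}, the tail does not pass inside
$\beta_{\hat\eps}$. For $\sqrt m\leq y\leq y_0<1$, its tangent vector is within
\[
  \Ord(|d|/y+y)=\Ord(\Lambda^{-1/2}+y_0)
\]
of a downward tangent of $\eta_{\hat\eps}$, by \eqref{eq:m2}. The implied
constant is absolute, and we choose $\Lambda$ and $y_0$ to make this less than
$\delta$. The part with $y\geq y_0$ is within $\delta$ of $\tilde\sigma$ once
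$\cN$ is small enough. So the tail is guided.

If $s_0\in I_j$ and $v=0$, then $m=\fm_{\eps_j}$ and the tail ends exactly on
$\beta_{\eps_j}$. The two tails reach the same point of $\beta$, orthogonally and
from opposite sides, so they join smoothly.
\end{proof}

We call the family of closed geodesics with $s\in I_j$ the $j^{\rm th}$
\emph{band}. By the first variation formula they have a common length $L_j$. The
Jacobi field $\partial_s$ is normal to them. It equals $f$ in the lens and is
proportional to $m/y+y$ on the tails, so it never vanishes. The band is therefore
an immersion of $(\R/L_j\Z)\times I_j$, with induced metric of the form
$\rmd r^2+f^2\rmd s^2$.

\section{The classical flow}\label{sec:4}

We now insert the lens into $M$, confining its positive curvature to a thin core
by a conformal change. If $\tilde g=\rme^{2\varphi}g_1$, then
$K_{\tilde g}=\rme^{-2\varphi}(K_{g_1}-\Delta\varphi)$ and
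$X_{\tilde g}=\rme^{-\varphi}(X_{g_1}+\rmd\varphi(\xi^\perp)\partial_\perp)$,
where $\partial_\perp$ generates the rotation of $\xi$ towards its normal
$\xi^\perp$. Hence on $\cN$
\begin{equation}\label{eq:conformal}
  \rme^{2\varphi}\cR_{\tilde g}(\rme^{-\varphi}u_1)=-W-\cL\varphi,\qquad
  \cL\varphi:=\Delta\varphi+u_1\rmd\varphi(\xi)
  -(\partial_\perp u_1)\rmd\varphi(\xi^\perp).
\end{equation}
Here $\Delta$ and $\nabla$ refer to $g_1$. The operator $\cL$ is linear, and
$|\cL\varphi-\Delta\varphi|\leq C|\nabla\varphi|$. Let
$\rho(r)=\omega(1-r^2/a^2)$, which is positive exactly for $|r|<a$.

\begin{lemma}\label{lem:steep}
There are constants $C_1,c>0$ with the following property. Let
$b=\varrho(r)h(s)$, where $h\geq0$ and $\varrho(r)$ is $\rho(r)$ or $\rho(r/4)$.
Wherever $h''\geq C_1(h+|h'|)$, we have
\[
  \cL b\geq c\varrho h''\qquad\mbox{and}\qquad
  \cL\log(1+tb)\geq\frac{ct\varrho h''}{1+tb},
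\]
the latter provided that $t\geq0$ and $t|\nabla b|\leq1$.
\end{lemma}
\begin{proof}
We have
$\cL b-|\nabla b|\geq(\varrho''-C|\varrho'|)h+\varrho(f^{-2}h''-C|h'|)$.
Near the ends of the support of $\varrho$, $\varrho''\geq C|\varrho'|$. So
$\varrho''-C|\varrho'|\geq-C'\varrho$ everywhere, and
$\cL b-|\nabla b|\geq c\varrho h''$ for large $C_1$. Finally,
\[
  \cL\log(1+tb)=\frac{t}{1+tb}\Bigl(\cL b-\frac{t|\nabla b|^2}{1+tb}\Bigr).\qedhere
\]
\end{proof}

We say that $h\geq0$ is \emph{steep} where $h''\geq C_1(h+|h'|)$. Sums of steep
functions are steep. The functions $s^2$ and $\omega(\pm(s-s_*))$ are steep when
$s$ and $s_*$ are small.

Choose $C_2$ so large that $g'=\exp(2C_2\rho(r/4)s^2)g_1$ has curvature at most
$-1$ along $\sigma$. By lemma \ref{lem:glue} in the appendix, there is a metric
$g_2$ on $M$ with curvature at most $-\frac12$, which equals $g'$ near
$\sigma([-5a,5a])$ and equals $g_0$ outside a thin neighbourhood of
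$\sigma([-4a,4a])$. It is as $C^1$-close to $g_0$ as we please.

We use two small widths, choosing first $w_1$ and then $w\ll w_1$. Define the
\emph{box}, the \emph{core} and the \emph{gate} by
\[
  \cB=\{|r|\leq5a,\ |s|\leq w_1\},\qquad \cC=\{|r|\leq3a,\ |s|\leq4w\},
\]
\[
  G=\Omega\cap D_{10a}\cap\{|r|<a\},
\]
the last in Fermi coordinates. We require that $\cB\subset\Omega\cap D_{6a}$,
that $g_2=g'$ near $\cB$, and that $s^2$ is steep for $|s|\leq w_1$.

Fix a smooth even function $H$ with $H=0$ on $[-1,1]$, $H(s)=\omega(s-1)$ near
$s=1$, $H''>0$ for $s>1$, and $H(s)=s^2$ for $s\geq4$. Then $H+|H'|\leq CH''$ on
$[-4,4]$, so $w^2H(s/w)$ is steep on $[-w_1,w_1]$ for small $w$. Let
\[
  g_3=\rme^{2\alpha}g_1\ \mbox{ on }\cB,\qquad \alpha=C_2\rho(r/4)w^2H(s/w),
\]
and $g_3=g_2$ elsewhere. For $|s|\leq w$ this is the lens itself, so for large
$j$ the bands consist of closed geodesics of $g_3$. Put $W_*=W+\cL\alpha$, a
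function on the part of $\cN$ over $\cB$. By lemma \ref{lem:steep} and
\eqref{eq:u1}, $W_*\geq W\geq0$, and
\begin{equation}\label{eq:slack}
  W_*>0\quad\mbox{where $|r|\leq a$ and either $|s|>w$ or $\eps'(s)>0$.}
\end{equation}

A smooth metric $g=\rme^{2\varphi}g_3$ is \emph{admissible} if $\varphi$ vanishes
on $\Omega\setminus G$, $\varphi$ and $\rmd\varphi$ vanish on $\sigma$, and
\begin{equation}\label{eq:adm}
  \|\varphi\|_{C^2(M)}\leq w,\qquad \cL\varphi\geq-\tfrac12W_*\quad\mbox{over }\cB.
\end{equation}
Admissible metrics are bounded in $C^2$ independently of $w_1$ and $w$, and have
$\sigma$ as a geodesic. For small $w$ they satisfy $(*)$, and $K_g\leq-\frac14$
outside $\cC$. To see the last point, note that $g_3=g_2$ for $|s|\geq4w$, while
for $|r|\geq3a$ we have $K_{g_1}=-1$ and, by the proof of lemma \ref{lem:steep},
$\Delta\alpha\geq0$.

A \emph{passage} is a $g$-geodesic segment in $\cB$ which joins the two ends
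$r=\pm5a$. Since $\ddot s$ is bounded, $\dot s=\Ord(\sqrt{w_1})$ along a passage.
We take $w_1$ so small that the tangent vectors of passages lie in $\cN$.

\begin{lemma}\label{lem:u}
Let $w$ be small enough and $g$ admissible. There is a bounded function $u$ on
$SM$, Lipschitz along orbits, such that $\cR_g(u)\leq0$ at almost every time on
every orbit. The inequality is strict on geodesics which contain no passage.
Almost every orbit meets the open set $U$ of vectors near which $u$ is smooth and
$\cR_g(u)<0$.
\end{lemma}
\begin{proof}
On a passage put $u=\rme^{-\alpha-\varphi}u_1$. By \eqref{eq:conformal} and
\eqref{eq:adm},
\begin{equation}\label{eq:passage}
  \rme^{2(\alpha+\varphi)}\cR_g(u)=-W_*-\cL\varphi\leq-\tfrac12W_* .
\end{equation}
Extend $u$ forwards and backwards by $\dot u+u^2-1=0$ until it vanishes. The
forward extension is a tail and the backward one is a reversed tail. They lie in
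the region where $g=g_0$, so $\cR_g(u)=0$ on them. By proposition \ref{prop:lens}
and lemma \ref{lem:guided}, an extension does not return to $\cB$, and a forward
extension does not overlap a backward one. So the extended passages on any
geodesic have disjoint interiors.

Suppose next that a geodesic is in $\cC$ at time $0$ but is not then on a passage.
The fields $X_g$ are uniformly Lipschitz and $\sigma$ is a geodesic, so
Gronwall's inequality gives $|\dot s(0)|\geq cw_1$. Hence there is $t_1=c'w_1$
such that, for $|t|\leq3t_1$, the geodesic stays in $\cB\cap\{|r|<4a\}$ and
$|\dot s|\geq cw_1/2$. During this time it can be in $\cC$ only for
$|t|=\Ord(w/w_1)$. For each such crossing take time $0$ to be its first moment in
$\cC$. The resulting intervals $[-t_1,t_1]$ are disjoint from each other and from
the extended passages. On such an interval let $K_+=\max(K_g+\frac14,0)$, let
$\bar K_+$ be its mean, and put
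\[
  u(t)=\int_{-t_1}^t(\bar K_+-K_+)\,\rmd t'.
\]
Then $u$ vanishes at both ends. Since $\int K_+\rmd t=\Ord(w/w_1)$, for small $w$
we have $\cR_g(u)\leq\bar K_++u^2-\frac14<0$.

At all other times put $u=0$, so that $\cR_g(u)=K_g\leq-\frac14$.

It remains to prove the last assertion. An orbit which leaves $\Omega$ meets $U$.
The orbits which stay in $\Omega\setminus D_{6a}$ are $g_0$-geodesics, and form a
null set by lemma \ref{lem:trapped}. Any other orbit makes a crossing as in
$(*)$. If the crossing contains no passage, it has a point outside $\cB$ which is
either in $G$ or just beside a long side of $\cB$ with $|r|<5a$. Near that point
$u=0$, so the orbit meets $U$. If it contains a passage, then by
\eqref{eq:passage} its tangent vector at $r=0$ belongs to $U$, unless the passage
touches $|s|=w_1$ or has $v=0$. These exceptions lie in finitely many
one-parameter families of geodesics, which form a null set.
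\end{proof}

We shall use the following results on the geodesic flow of a smooth closed
surface, with Liouville measure.
\begin{enumerate}
\item[(A)] Suppose an open set $U\subset SM$ carries a continuous field of cones
in the planes of perpendicular Jacobi data $(J,\dot J)$, and that at every return
of an orbit to $U$ the initial cone is mapped strictly inside the final one.
Then, on the union of the orbits through $U$, $\chi^+>0$ almost everywhere and
the ergodic components are open up to null sets (\cite{BG}; see also \cite{KB}).
\item[(B)] If the flow is ergodic and $\chi^+>0$ almost everywhere, it is
Bernoulli \cite{KB}.
\item[(C)] Suppose the genus is at least two and there are no conjugate points.
Then the flow is topologically transitive \cite{E1}. It is Anosov if no non-zero
perpendicular Jacobi field is bounded on $\R$ \cite{E2}.
\end{enumerate}

\begin{proposition}\label{prop:flow}
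An admissible metric has no conjugate points and satisfies (ii) of theorem
\ref{thm:main}. If in addition $W_*+\cL\varphi>0$ over $\cB\cap\{r=0\}$, its
geodesic flow is Anosov.
\end{proposition}
\begin{proof}
For a Jacobi field $J$ put $\cQ=J(\dot J-uJ)$. Then
\begin{equation}\label{eq:Q}
  \dot\cQ=(\dot J-uJ)^2-\cR_g(u)J^2\geq0.
\end{equation}
If $J$ vanishes twice, then $\dot\cQ=0$ between the zeros. So $\dot J=uJ$ there,
and $J\equiv0$. Thus there are no conjugate points.

On $U$ the form in \eqref{eq:Q} is positive definite, so (A) applies to the cones
$\{\cQ\geq0\}$. By lemma \ref{lem:u} its conclusion holds on a set of full
measure. A topologically transitive flow cannot have two ergodic components
which are open up to null sets. So the flow is ergodic by (C), and Bernoulli by (B).

Under the additional hypothesis, every geodesic contains an interval on which
$\cR_g(u)<0$, by \eqref{eq:passage} and lemma \ref{lem:u}. Suppose $J\not\equiv0$
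is bounded. Then $\dot\cQ\geq\cQ^2/\sup J^2$, so $\cQ$ would blow up in finite
positive or negative time unless $\cQ\equiv0$. But $\dot\cQ>0$ on that interval.
Hence no such $J$ exists, and (C) applies.
\end{proof}

\section{Eigenfunctions from a band of closed geodesics}\label{sec:5}

In this section $g$ is any smooth metric on $M$. We assume given a compact
interval $I$ and an immersion
\[
  \iota:(\R/L\Z)\times I\to M,\qquad \iota^*g=\rmd r^2+f(r,s)^2\rmd s^2,
\]
such that for $r$ in some open interval each point $\iota(r,s)$ has only one
pre-image. Let $s_-<s_+$ be interior points of $I$. Let $b\geq0$ be a smooth
function on $M$ with
\begin{equation}\label{eq:b}
  b(\iota(r,s))=\rho(r)\bigl(\omega(s-s_+)+\omega(s_--s)\bigr),
\end{equation}
where $\rho\geq0$ is smooth and has mean $\bar\rho>0$. Write $\Delta_t$ and
$\rmd A_t$ for the Laplace operator and the area element of $(1+tb)g$.

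\begin{proposition}\label{prop:mode}
For any $\tau,\delta>0$ there are $t\in(0,\tau)$ and an eigenvalue
$\lambda>1/\delta$ of $-\Delta_t$, all of whose normalised eigenfunctions satisfy
$\int_M b|\psi|^2\rmd A_t<\delta$.
\end{proposition}

We first construct approximate solutions. Their error is not small in $L^2$, but
its main part is located where $Eb$ is large. Norms are those of $L^2(M,g)$.

\begin{lemma}\label{lem:quasi}
For a sequence $E\to\infty$ there are $\Psi\in C^\infty(M)$ and
$F_0,F_1\in L^2(M)$ such that $\|\Psi\|\geq c>0$,
\[
  (-\Delta_0-E)\Psi=F_0+\sqrt{Eb}\,F_1,\qquad
  \|F_0\|+\|F_1\|+\|\sqrt{Eb}\,\Psi\|\to0.
\]
\end{lemma}
\begin{proof}
On the cylinder, $-f^{1/2}\Delta_0f^{-1/2}=-\partial_r^2+\cA_r$, where $\cA_r$ is
$-\partial_sf^{-2}\partial_s$ plus a smooth real potential. Let $\bar\cA$ be the
mean of $\cA_r$ over $r$, a Sturm--Liouville operator in $s$. For large
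$k\in(2\pi/L)\N$ define $x$ and $d$ by
\[
  k^2\omega(x)=x^{-4},\qquad d=x^2.
\]
Then $d\to0$, and $k^{-1}d^{-n}\to0$ for every $n$. Let $\chi$ be the normalised
Dirichlet ground state of $\bar\cA$ on $[s_--x,s_++x]$, with eigenvalue $E_0$,
and put $E=k^2+E_0$. The number $E_0$ and each derivative of $\chi$ are bounded
uniformly in $k$. If $y$ is the distance from $s$ to the nearer end of this
interval, then $|\chi|\leq Cy$ and
\begin{equation}\label{eq:wall}
  k^2\omega(x-y)\leq d^{-2}\rme^{-y/d}\quad(y\geq0),\qquad
  k^2\omega(x-y)\geq cd^{-2}\quad(0\leq y\leq d).
\end{equation}

Multiply $\chi$ by a cut-off at scale $d$, equal to $1$ for $y\geq d$ and to $0$
near $y=0$, and call the result $\chi_0$. Then $h=(\bar\cA-E_0)\chi_0$ is supported
in $y\leq d$, and $|h|\leq C/d$. The right-hand side of
\[
  2\rmi\,\partial_r\chi_1=(\cA_r-E_0)\chi_0-\rho h/\bar\rho
\]
has mean zero in $r$, so the solution with $\chi_1(0,s)=0$ is periodic. Each of
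its derivatives is bounded by a power of $1/d$. For
$\Psi_0=f^{-1/2}\rme^{\rmi kr}(\chi_0+k^{-1}\chi_1)$ we find
\[
  (-\Delta_0-E)\Psi_0=f^{-1/2}\rme^{\rmi kr}\rho h/\bar\rho+\Ord(k^{-1}d^{-n})
\]
for some $n$. By \eqref{eq:b} and \eqref{eq:wall}, the first term is $\sqrt{Eb}$
times a bounded function supported on a set of area $\Ord(d)$. Also
\[
  \int Eb|\Psi_0|^2f\,\rmd r\,\rmd s\leq
  C\int_0^\infty d^{-2}\rme^{-y/d}y^2\rmd y+\littleo(1)=\Ord(d)+\littleo(1).
\]
Define $\Psi$ by summing $\Psi_0$ over pre-images under $\iota$. It is smooth,
since $\Psi_0$ vanishes near the boundary of the cylinder. This summation
commutes with $\Delta_0$ and with multiplication by functions on $M$, and is
bounded on $L^2$ because the number of pre-images is bounded. The lower bound on
$\|\Psi\|$ comes from the part where there is only one pre-image.
\end{proof}

The next lemma is a standard form of spectral averaging. Let
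$T_t=-\Delta_0-E-tEb$.

\begin{lemma}\label{lem:average}
For $\nu>0$ and $F\in L^2(M)$,
\[
  \int_\R\|(T_t-\rmi\nu)^{-1}\sqrt{Eb}\,F\|^2\rmd t\leq\frac{\pi}{\nu}\|F\|^2.
\]
\end{lemma}
\begin{proof}
For $\Im t\geq0$ let $\phi=(T_t-\rmi\nu)^{-1}\sqrt{Eb}\,F$, and let
$S(t)=\langle\sqrt{Eb}\,\phi,F\rangle$, the inner product being linear in its
first argument. Then $S$ is holomorphic and
\[
  \Im S=\nu\|\phi\|^2+(\Im t)\|\sqrt{Eb}\,\phi\|^2.
\]
Since $|S|\leq\|F\|\,\|\sqrt{Eb}\,\phi\|$, it follows that $|S|\leq\|F\|^2/\Im t$.
By the Herglotz representation, $S$ is the Stieltjes transform of a positive
measure of mass at most $\|F\|^2$. Hence $\int_\R\Im S\,\rmd t\leq\pi\|F\|^2$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:mode}]
We may assume that $\tau\max b\leq1$. Fix $\nu\in(0,1)$. We have
$T_t\Psi=F_0+\sqrt{Eb}\,F_1-t\sqrt{Eb}\,(\sqrt{Eb}\,\Psi)$, so the two lemmas give
\[
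  \int_0^\tau\|(T_t-\rmi\nu)^{-1}T_t\Psi\|^2\rmd t\to0\qquad\mbox{as }E\to\infty.
\]
If $T_t$ has no eigenvalue in $[-\nu,\nu]$, the integrand is at least
$\frac12\|\Psi\|^2$. If it has one, the eigenfunction $\phi$ satisfies
$|(-\Delta_t-E)\phi|=(1+tb)^{-1}|T_t\phi|\leq\nu|\phi|$ pointwise. Therefore, for
large $E$, the set
\[
  \mathcal T=\{t\in(0,\tau):-\Delta_t\mbox{ has an eigenvalue in }[E-\nu,E+\nu]\}
\]
has measure at least $\tau/2$.

We now count as in \cite{Ha}. The ordered eigenvalues $\lambda_n(t)$ of
$-\Delta_t$ are continuous, non-increasing and piecewise analytic. By the min-max
principle $\lambda_n(t)\geq\frac12\lambda_n(0)$, so by Weyl's law at most $CE$ of
them visit $[E-\nu,E+\nu]$, with $C$ depending only on $g$. Outside a finite set
of $t$, those which coincide have equal derivatives. First-order perturbation
theory then gives
\[
  -\dot\lambda_n=\lambda_n\int_M\frac{b}{1+tb}|\psi|^2\rmd A_t
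\]
for \emph{every} normalised $\psi$ in the eigenspace. If the proposition were
false, we would have $-\dot\lambda_n\geq\delta E/4$ for almost all $t$ at which
$\lambda_n\in[E-\nu,E+\nu]$. Each $\lambda_n$ would spend time at most
$8\nu/(\delta E)$ there, and $\mathcal T$ would have measure at most
$8C\nu/\delta$. For small $\nu$ this is a contradiction.
\end{proof}

\section{Proof of theorem \ref{thm:main}}\label{sec:6}

Call a smooth function $b\geq0$ on $M$ \emph{permitted} if it vanishes on $\sigma$
and on $\Omega\setminus G$, and if on $G\cap\{|s|\leq2w\}$ it equals
$\rho(r)h(s)$, with $h$ steep outside a compact subset of $\{\eps'>0\}$. For such
$b$ and small $t\geq0$,
\begin{equation}\label{eq:permitted}
  \cL\log(1+tb)\geq-C_b\,t\,W_*\quad\mbox{over }\cB.
\end{equation}
Indeed, by lemma \ref{lem:steep} the left-hand side is non-negative outside a
compact set on which $W_*>0$ by \eqref{eq:slack}, and on that set it is $\Ord(t)$.

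\emph{Construction of the metric.} Take $j_0\geq3$ so large that, for $j\geq j_0$,
the $j^{\rm th}$ band exists and $I_j\subset(0,w)$. For each such $j$ choose
$s_-<s_+$ in the interior of $I_j$. Choose also a smooth non-decreasing function
$\zeta_j$ which rises from $0$ to $1$ within a compact part of the gap between
$I_{j+1}$ and $I_j$. Put
\[
  h_j(s)=\omega(s-s_+)+\zeta_j(s)\omega(s_--s)+\omega(-s).
\]
Let $b_j\geq0$ be a smooth function which equals $\rho(r)h_j(s)$ on $G$, vanishes
on $\Omega\setminus G$, and is positive on $M\setminus\Omega$. (Cut off $\rho h_j$
outside $\Omega$, and add a non-negative function whose zero set is $\Omega$.)
Then $b_j$ is permitted, and
\begin{equation}\label{eq:zeros}
  \{b_j=0\}\subset(\Omega\setminus G)\cup\bigl(G\cap\{0\leq s\leq2^{1-j}\}\bigr).
\end{equation}
By lemma \ref{lem:guided}, each band lies in $\Omega$ and crosses $G$ exactly
once. Hence $b_j$ has the form \eqref{eq:b} on the $j^{\rm th}$ band, and it
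vanishes on all later bands.

Starting from $g^{(j_0-1)}=g_3$, we define inductively
\[
  g^{(j)}=(1+t_jb_j)g^{(j-1)}=\rme^{2\varphi_j}g^{(j-1)}.
\]
The earlier steps do not change the metric on the $j^{\rm th}$ band, so
proposition \ref{prop:mode} applies to $g^{(j-1)}$ and $b_j$. Outside the
$1/j$-neighbourhood of its zero set, $b_j$ has a positive lower bound. We can
therefore choose $t_j>0$, as small as we wish, so that $g^{(j)}$ has an eigenvalue
greater than $j$ all of whose normalised eigenfunctions have mass less than $1/j$
outside that neighbourhood. Spectral projections depend continuously on the
metric. So every metric sufficiently $C^2$-close to $g^{(j)}$ has a real
normalised eigenfunction $\psi_j$ with the same two bounds.

We choose the $t_j$ to decrease so fast that $\varphi=\sum_j\varphi_j$ converges
and is as small as we wish in $C^\infty$, and that $g=\rme^{2\varphi}g_3$ is close
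enough to each $g^{(j)}$ to have such an eigenfunction $\psi_j$. By
\eqref{eq:permitted} we may also require
$\|\varphi_j\|_{C^2}\leq2^{-j}w$ and $\cL\varphi_j\geq-2^{-j}W_*$. Then
\begin{equation}\label{eq:room}
  \|\varphi\|_{C^2}\leq\tfrac14w,\qquad\cL\varphi\geq-\tfrac14W_*,
\end{equation}
and $g$ is admissible. It equals $g_0$ on $\Omega\setminus D_{6a}$, which is a
neighbourhood of $\gamma$. It is $C^1$-close to $g_0$, and it equals
$\rme^{2\varphi}g_0$ outside $V$.

\emph{Proof of (ii) and (iii).} By proposition \ref{prop:flow}, only the
approximation by Anosov metrics remains. Take a permitted $b$ with $h(s)=s^2$. By
\eqref{eq:permitted} and \eqref{eq:room}, $(1+tb)g$ is admissible for small
$t>0$. It satisfies the additional hypothesis of proposition \ref{prop:flow}, by
lemma \ref{lem:steep} for $|s|\leq2w$ and by \eqref{eq:slack} for $|s|\geq2w$. So
it is Anosov, and it tends to $g$ as $t\to0$.

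\emph{Proof of (i).} Let $\mu$ be the semi-classical measure of any subsequence of
$(\psi_j)$ which has one. By \eqref{eq:zeros}, the support of $\mu$ lies over the
closed set
\[
  (\Omega\setminus G)\cup\sigma([-a,a]).
\]
The support is invariant, so it consists of complete geodesics in this set. By
$(*)$, any of them which meets $D_{6a}$ crosses $G$, and must therefore be
$\sigma$ or $\bar\sigma$. These two orbits are not recurrent, so they have measure
zero. The others are $g_0$-geodesics in $\Omega\setminus D_{6a}$, and lemma
\ref{lem:trapped} shows that $\mu$ is a combination of $\delta_\gamma$ and
$\delta_{\bar\gamma}$. As the $\psi_j$ are real, $\mu$ is invariant under
$\xi\mapsto-\xi$. Hence $\mu=\frac12(\delta_\gamma+\delta_{\bar\gamma})$. Since
the subsequence was arbitrary, this is the semi-classical measure of the whole
sequence. \hfill$\Box$

\appendix
\section{Appendix: Gluing in negative curvature}

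The metric $g_2$ of section \ref{sec:4} is obtained by a standard logarithmic
cut-off.

\begin{lemma}\label{lem:glue}
Let $g'$ be a metric near $\sigma([-5a,5a])$ which equals $g_0$ for $|r|\geq4a$.
Suppose that along $\sigma$ it agrees with $g_0$ to first order and has curvature
at most $-1$. Then there is a metric $g_2$ on $M$ with curvature at most
$-\frac12$, equal to $g'$ near $\sigma([-5a,5a])$. It can be taken equal to $g_0$
outside any given neighbourhood of $\sigma([-4a,4a])$, and arbitrarily
$C^1$-close to $g_0$.
\end{lemma}
\begin{proof}
Let $y$ be the signed distance from $\sigma$, so that $g'-g_0$ is $y^2$ times a
smooth tensor. For small $\tau>0$ put $\zeta(y)=\vartheta(-1-\tau\log|y|)$. This
function equals $1$ near $y=0$, vanishes for $|y|\geq\rme^{-1/\tau}$, and
satisfies $|y\zeta'|+|y^2\zeta''|=\Ord(\tau)$. Let $g_2=g_0+\zeta(g'-g_0)$. On the
support of $\zeta$, both $g_2$ and $g'$ are within $\Ord(\tau)$ of $g_0$ in $C^1$,
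and
\[
  \partial^2g_2=(1-\zeta)\,\partial^2g_0+\zeta\,\partial^2g'+\Ord(\tau).
\]
The curvature is affine in the second derivatives of the metric, with
coefficients depending smoothly on the metric and its first derivatives.
Therefore $K_{g_2}=-(1-\zeta)+\zeta K_{g'}+\Ord(\tau)\leq-1+\Ord(\tau)$.
\end{proof}

\end{document}
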